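# Zero density in arithmetic dynamics without an open image theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a rational map over a number field, and let $\alpha$ be a non-periodic point whose $n$-th preimages form a bounded number of Galois orbits. We prove that the primes modulo which $\alpha$ is periodic have a density, equal to the fixed-point proportion of the arboreal Galois representation. We then prove that this density is zero over a finite extension, unless $f$ is a power, Chebyshev or Lattès map. No extension is needed if $f$ is a polynomial that is not a composition of linear, power and Chebyshev polynomials. In particular, in each degree $d\ge2$, for 100% of monic integer polynomials the prime divisors of every orbit have density exactly zero. The proofs use no conjectures and do not determine the Galois group.

## 1. Introduction

Let $K$ be a number field, and let $\mu$ be the Haar probability measure on $\Gamma=\mathrm{Gal}(\bar K/K)$. Let $f\in K(x)$ have degree $d\geq 2$, and let $\alpha\in\mathbb P^1(K)$. The sets $T_n=f^{-n}(\alpha)$ form a rooted tree $T$ on which $\Gamma$ acts. Its *fixed-point proportion* is
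$$\mathcal F_K(f,\alpha)=\mu\{g\in\Gamma: g\text{ fixes an end of }T\}.$$
Arboreal Galois theory began with the study of the sets of primes
$$\mathrm{Per}(f,\alpha)=\{\mathfrak p:\alpha\text{ is periodic modulo }\mathfrak p\},$$
$$\mathrm{Div}(f,a,\alpha)=\{\mathfrak p: f^n(a)\equiv\alpha \bmod\mathfrak p\text{ for some }n\text{ with }f^n(a)\ne\alpha\},$$
where $a\in\mathbb P^1(K)$. For fixed $n$, and all but finitely many $\mathfrak p$ in either set, Frobenius fixes a point of $T_n$. Hence, by Chebotarev's theorem,
$$\text{both sets have upper density at most }\mathcal F_K(f,\alpha).\tag{1}$$
Densities are natural densities throughout.

Jones and Rouse [JR] studied multiplication by a prime on a product of an abelian variety and a torus. They proved that the density of $\mathrm{Per}$ equals $\mathcal F$ there, and computed positive values such as $11/21$. For maps that do not come from algebraic groups, the basic problem is to show that $\mathcal F=0$.

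### Previous results

- **General maps.** Benedetto, Ghioca, Hutz, Kurlberg, Scanlon and Tucker [B+] showed under general hypotheses that the upper densities are less than $1$.
- **Typical maps.** Odoni [O2] proved that for each $\varepsilon>0$, for 100% of monic integer polynomials of degree $d$, the prime divisors of each orbit have upper density less than $\varepsilon$. See also [Ju].
- **Particular families.** Density zero is known for families in which enough of the Galois group can be computed. These include $x^2-x+1$ [O1], several quadratic families [J2, JM], and many $x^d+c$ with $\alpha=0$ and $\zeta_d\in K$ [HJM].
- **Conditional results.** Open image theorems in degrees $2$ and $3$ [GNT, BT] give density zero. They assume the $abc$ or Vojta conjectures, in addition to stability or eventual stability.
- **Transcendental base point.** Fariña-Asategui and Radi [FR] determined the fixed-point proportion over $\bar K(t)$ for all polynomials, and Radi [R] treated a large class of rational maps. Their route to a base point $\alpha\in K$ requires an open image theorem, which is not known in general.

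### New results

Call $(f,\alpha)$ *eventually stable* if $\alpha$ is not periodic and the number of $\Gamma$-orbits on $T_n$ is bounded. This holds, for example, if $f$ is a polynomial and every $f^n(x)-\alpha$ is irreducible. Call $f$ *special* if it is a Lattès map or is conjugate over $\bar K$ to $x^{\pm d}$ or to plus or minus a Chebyshev polynomial.

Our first theorem extends [JR, Theorem 3.2] from algebraic groups to arbitrary finite morphisms. The definitions above make sense in that generality.

**Theorem A.** *Let $f$ be a finite surjective endomorphism of a quasi-projective variety $V/K$. Let $\alpha\in V(K)$, and suppose $(f,\alpha)$ is eventually stable. Then $\mathrm{Per}(f,\alpha)$ has a density, equal to $\mathcal F_K(f,\alpha)$. If $\alpha$ is preperiodic, then $\mathcal F_K(f,\alpha)=0$.*

The second is a converse to the results of Jones and Rouse: positive density persists over all number fields only for maps that come from algebraic groups.

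**Theorem B.** *Let $f\in K(x)$ have degree at least $2$, and let $(f,\alpha)$ be eventually stable.*

1. *If $f$ is not special, then $\mathcal F_{K'}(f,\alpha)=0$ for a finite extension $K'/K$ whose degree is bounded in terms of $f$ alone.*
2. *If $f$ is special and $\alpha$ is not preperiodic, then $\mathcal F_{K'}(f,\alpha)>0$ for every finite extension $K'/K$.*

An extension can be necessary, since $x^3+2$ permutes $\mathbb F_p$ when $p\equiv2 \pmod 3$. See also Example 8.2. For polynomials it is necessary only within the class that occurs in Schur's conjecture on permutation polynomials. Say that a polynomial is of *Schur type* if it is a composition over $\bar K$ of linear, power and Chebyshev polynomials.

**Theorem C.** *Let $f\in K[x]$ have degree $d\ge2$, and let $(f,\alpha)$ be eventually stable.*

1. *If $f$ is not of Schur type, then $\mathcal F_K(f,\alpha)=0$.*
2. *Suppose that $d$ is prime and $f$ is not special, or that $f=x^d+c$ and $0$ is not preperiodic. Then, outside a set of primes of density zero, $\alpha$ is periodic modulo $\mathfrak p$ if and only if $f$ permutes $\mathbb F_{\mathfrak p}$. If moreover $(f(x)-f(y))/(x-y)$ is absolutely irreducible, as it is when $d=2$, then $\mathcal F_K(f,\alpha)=0$.*

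The following consequences have no stability hypothesis.

**Corollary D.**

1. *Let $f\in\mathbb Z[x]$ have degree $d$ and not be of Schur type. Suppose $f(0)\neq0$ and $f\equiv ux^d \pmod p$ for a prime $p\nmid u$, as happens if $f$ is Eisenstein. Then $\mathrm{Div}(f,a,0)$ has density zero for all $a\in\mathbb Q$.*
2. *Let $f\in K[x]$ not be of Schur type. Then $\mathcal F_K(f,\alpha)=0$ for every $\alpha\in K$ that is non-integral at some prime of good reduction.*
3. *Fix $d\ge2$, and order the monic $f\in\mathbb Z[x]$ of degree $d$ by height. For 100% of them, all iterates are irreducible and $\mathrm{Div}(f,a,0)$ has density zero for all $a\in\mathbb Q$.*
4. *Let $f=x^2+c$, where $c\in\mathbb Q\setminus\{0,-2\}$ has odd denominator. Then $\mathrm{Div}(f,a,\alpha)$ has density zero for every $\alpha\in\mathbb Q$ and every $a\in\mathbb Q$ with infinite orbit.*

We do not prove eventual stability in general. Jones and Levy [JL] conjectured it for all non-periodic $\alpha$, and Tucker and Zhu [TZ] found a counterexample involving a power map and a preperiodic point. For non-preperiodic $\alpha$ it would follow from the dynamical Lehmer conjecture [JL, §3.1].

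### Method

We first show that if $\mathcal F>0$, then there is an open subset of $\Gamma$ in which *every* element fixes an end. Such a set contains actual Frobenius elements. Modulo the corresponding primes $\alpha$ is periodic, so its forward orbit is also a backward orbit. This turns a question about preimages of unbounded degree into a question about the rational points $f^i(\alpha)$, to which Faltings's theorem applies.

## 2. A rigidity theorem for groups acting on trees

In this section $\Gamma$ is any second countable profinite group. It acts continuously on a rooted tree $T$ in which each vertex has between $1$ and $d$ children. We assume that the number of orbits on the level $T_n$ is bounded. Write $\partial T$ for the space of ends $\xi=(\xi_n)$.

The letters $N,N'$ denote open normal subgroups. The number of $N$-orbits on $T_n$ is also bounded, so $N\backslash\partial T=N\backslash T_n$ for large $n$. Let $M_N(g)$ be the number of fixed points of $g$ on the finite set $N\backslash\partial T$.

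**Lemma 2.1.** *On a finite continuous $\Gamma$-set, the average number of fixed points of an element of $gN$ equals the number of $g$-stable $N$-orbits. In particular, it is an integer.*

*Proof.* A point of an $N$-orbit $O$ is fixed with probability $1/|O|$ if $gO=O$, and with probability $0$ otherwise. ∎

**Lemma 2.2.** *Let $C=gN$, let $M\geq1$ be an integer, and let $X(h)$ be the number of vertices of $T_n$ fixed by $h$. If $X(h)>M$ for some $h\in C$, then*
$$\mathbb E_C\big[X\,\mathbf 1_{X>M}\big]\ge \frac1{(dM)!}.$$

*Proof.* Let $X_w(h)$ count the fixed vertices of $T_n$ descending from a vertex $w$. Let $k$ be the largest level at which $X_w(h)>M$ for some $w\in T_k$ and $h\in C$. Then $k<n$. Let $b$ be the maximum of $X_w(h)$ over $w\in T_k$ and $h\in C$. The maximality of $k$ gives $M<b\le dM$.

Consider the $\Gamma$-set of ordered $b$-tuples of distinct vertices of $T_n$ with a common ancestor in $T_k$. The number of these fixed by $h\in C$ is
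$$b!\cdot\#\{w\in T_k:X_w(h)=b\}\ \le\ b!\,X(h)\mathbf 1_{X(h)>M}.$$
The average of the left side is positive, so it is at least $1$ by Lemma 2.1. ∎

Call a coset $C=gN$ *rigid* if there is an $M\ge1$ such that $M_{N'}(h)=M$ for all $h\in C$ and all $N'\subseteq N$.

**Theorem 2.3.** *Almost every element that fixes an end lies in a rigid coset. Every rigid coset $C$ has the following properties.*

1. *Every element of $C$ fixes an end.*
2. *There is a constant $B(C)$ with this property. For any $n$, consider the pairs $(\xi,v)\in\partial T\times T_n$ that are fixed by some element of $C$. The level of the last common ancestor of $\xi$ and $v$ takes at most $B(C)$ values.*

*Proof.* Choose a neighbourhood basis $N_1\supseteq N_2\supseteq\cdots$ of the identity. By Lemma 2.1,
$$\mathbb E_{gN}[M_{N'}]=M_N(g)\qquad(N'\subseteq N).\tag{2}$$
So $(M_{N_j})$ is a martingale with nonnegative integer values, and it is almost surely eventually constant. (Martingales were introduced into this subject by Jones [J1]. Counting fixed orbits, rather than fixed vertices, gives one with no further hypothesis.)

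Thus almost every element that fixes an end lies in one of the countably many sets
$$A=\{h: M_{N_j}(h)=M\text{ for all }j\ge j_0\},\qquad M\ge1.$$
Put $\varepsilon=1/(M\,(dM)!)$. By Lévy's zero–one law, almost every $g\in A$ lies in a coset $C=gN_k$, with $k\ge j_0$, in which $A$ has relative measure greater than $1-\varepsilon$.

Let $j\ge k$ and $X=M_{N_j}$. On $C$, the function $X$ has mean $M$ by (2), and it equals $M$ with probability greater than $1-\varepsilon$. Hence
$$\mathbb E_C[X\mathbf 1_{X\ne M}]<M\varepsilon=1/(dM)!.$$
Now $X$ counts the fixed vertices at a deep level of the quotient tree $N_j\backslash T$, whose vertices also have at most $d$ children. Lemma 2.2 gives $X\le M$ on all of $C$. Since $X$ is locally constant with mean $M$, it equals $M$ on all of $C$. By (2), the same holds for $M_{N'}$ for every $N'\subseteq N_k$. So $C$ is rigid.

(1) Let $h$ lie in a rigid coset. The sets $\{\xi:h\xi\in N_j\xi\}$ are closed, nonempty and nested. Any end in their intersection is fixed by $h$.

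(2) Write $C=gN$, and choose $N'\subseteq N$ acting trivially on $T_n$. By Lemma 2.1 and rigidity, the number of $g$-stable $N$-orbits on $(N'\backslash\partial T)\times T_n$ is
$$\mathbb E_C\big[M_{N'}\cdot\#\mathrm{Fix}_{T_n}\big]=M\,\mathbb E_C\big[\#\mathrm{Fix}_{T_n}\big]\le M\,|N\backslash\partial T|=:B(C).$$
A pair fixed by an element of $C$ determines such an orbit. The level of the last common ancestor is well defined and constant on each orbit. ∎

## 3. Proof of Theorem A

Spread out $V$, $\alpha$ and the finite morphism $f$ over a ring of $S$-integers. By finiteness, every iterated preimage of $\alpha$ has a reduction at each place $\mathfrak P$ of $\bar K$ over a prime $\mathfrak p\notin S$.

A *Frobenius element* at $\mathfrak P$ is any element of the decomposition group that induces Frobenius on the residue field. We allow $\mathfrak p$ to ramify in the field generated by $T$.

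Suppose a Frobenius element at $\mathfrak P$ fixes an end $\xi$. The reductions of the $\xi_n$ then form an infinite backward orbit in the finite set $V(\mathbb F_{\mathfrak p})$. Therefore
$$\text{every }\xi_n,\text{ including }\xi_0=\alpha,\text{ is periodic modulo }\mathfrak P.\tag{3}$$

Let $\varepsilon>0$. By Theorem 2.3, some finite union $W$ of rigid cosets has measure greater than $\mathcal F_K(f,\alpha)-\varepsilon$. By Chebotarev's theorem, the primes having a Frobenius element in $W$ have density at least $\mu(W)$. Those outside $S$ lie in $\mathrm{Per}(f,\alpha)$, by Theorem 2.3(1) and (3). With (1), this proves the first assertion.

Suppose $\alpha$ is preperiodic with eventual period $r$. If $\alpha$ is periodic modulo $\mathfrak p$, then $f^r(\alpha)\equiv\alpha$. Since $f^r(\alpha)\ne\alpha$, the set $\mathrm{Per}(f,\alpha)$ is finite. Hence $\mathcal F_K(f,\alpha)=0$. ∎

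## 4. From the backward orbit to the forward orbit

From now on $V=\mathbb P^1$. In Propositions 4.1, 5.3 and 6.1 we assume that $(f,\alpha)$ is eventually stable and $\alpha$ is not preperiodic.

Put $\alpha_i=f^i(\alpha)$. For $i,n\geq1$ define
$$S(i,n)=\{y\in\mathbb P^1(\bar K): f^n(y)=\alpha_i,\ f^{n-1}(y)\ne\alpha_{i-1}\}.$$
Given a coset $C$, call $i$ *$n$-good* if some element of $C$ fixes a point of $S(i,n)$. Applying $f^{n-k}$ shows that an $n$-good integer is $k$-good for $1\le k\le n$.

**Proposition 4.1.** *Let $j$ be so large that no $\alpha_i$ with $i>j$ is a critical value of $f^n$. For any rigid coset $C$, at most $B(C)$ of the integers $j+1,\dots,j+n$ are $n$-good.*

*Proof.* Let $I$ be the set of $k\in\{1,\dots,n\}$ such that $j+k$ is $n$-good. For $k\in I$, choose $y_k\in S(j+k,k)$ fixed by an element of $C$.

The elements of $C$ that fix $y_k$ form a nonempty open set. By Chebotarev's theorem, it contains a Frobenius element $\sigma_k$ at a place $\mathfrak P_k$ where:

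- $f$ has good reduction;
- $y_k$ is congruent to no other point of $f^{-k}(\alpha_{j+k})$;
- $f^{k-1}(y_k)\not\equiv\alpha_{j+k-1}$.

Indeed, these conditions exclude only finitely many primes. Since $C$ is rigid, $\sigma_k$ fixes an end, so $\alpha$ is periodic modulo $\mathfrak P_k$. Choose a single $m\ge n$ such that $m+j$ is divisible by all of these periods.

Fix $k\in I$, and let $\xi$ be an end fixed by $\sigma_k$. For $0\le s\le m$, both $\xi_{m-s}$ and $\alpha_{j+s}$ are periodic modulo $\mathfrak P_k$, by (3). Their images under $f^{m-s}$ are congruent. A map is injective on its periodic points, so
$$\xi_{m-s}\equiv\alpha_{j+s}\pmod{\mathfrak P_k}.$$

In particular, the fibres of $f^k$ over $\xi_{m-k}$ and over $\alpha_{j+k}$ have the same reduction as divisors. The reduction of $y_k$ occurs in it with multiplicity one. So there is a unique $v\in f^{-k}(\xi_{m-k})$ congruent to $y_k$, and uniqueness forces $\sigma_kv=v$. Moreover,
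$$f^{k-1}(v)\equiv f^{k-1}(y_k)\not\equiv\alpha_{j+k-1}\equiv\xi_{m-k+1}.$$
Thus $\sigma_k$ fixes $\xi$ and $v\in T_m$, whose last common ancestor has level exactly $m-k$. Theorem 2.3(2) gives $|I|\le B(C)$. ∎

## 5. Proof of Theorem B

Write $e_F(z)$ for the local degree of $F$ at $z$. Call a point *free* if it is not of the form $f^j(c)$ with $c$ critical and $j\ge1$. A free point has $d^j$ distinct preimages under $f^j$, all free.

We use the following criterion [M, Theorem 4.1]. Let $\mathcal E_f$ be the set of points with finite grand orbit. Then $f$ is special if and only if there is a positive integer valued function $\rho$ on $\mathbb P^1\setminus\mathcal E_f$, equal to $1$ at free points, such that
$$\rho(f(z))=e_f(z)\rho(z).\tag{4}$$

**Lemma 5.1.** *If $f$ is not special, there are $m\ge1$ and free points $a,b$ with $f^m(a)=f^m(b)$ and $e_{f^m}(a)<e_{f^m}(b)$.*

*Proof.* Suppose not. The backward orbit of a point $z\notin\mathcal E_f$ is infinite, and it meets each critical orbit in a finite set. So $z=f^m(a)$ for some free $a$ and some $m\geq0$. Put $\rho(z)=e_{f^m}(a)$.

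Replacing $a$ by an iterated preimage does not change this number. Two choices can therefore be compared at a common $m$, where they agree by assumption. The function $\rho$ satisfies (4), so $f$ is special. ∎

We next apply Faltings's theorem along the orbit of $\alpha$, in the spirit of [CJS, Pa]. It is convenient to use an ultrapower.

Let $\mathcal U$ be a nonprincipal ultrafilter on $\mathbb N$. Write $L^*=L^{\mathbb N}/\mathcal U$, and put
$$\mathbb K=\bigcup_{[L:K]<\infty}L^*\ \subset\ \bar K^*.$$
This field contains $\bar K$. Let $t_s\in K^*$ be the class of the sequence $(\alpha_{i-s})_i$, which has finite values for large $i$. Each $t_s$ is transcendental over $\bar K$, and $f(t_{s+1})=t_s$.

**Lemma 5.2.** *If $F\subset\mathbb K$ is an extension of $\bar K(t_s)$ of finite degree $q$, then $F/\bar K(t_s)$ has at most $2q$ branch points.*

*Proof.* Write $F=\bar K(t_s,\theta)$, with irreducible equation $Q(t_s,\theta)=0$. Choose a number field $L$ containing the coefficients of $Q$, with $\theta\in L^*$. The curve $Q=0$ then has infinitely many $L$-points. By Faltings's theorem, $F$ has genus at most $1$. Now apply Riemann–Hurwitz. ∎

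**Proposition 5.3.** *Suppose $f$ is not special. Put $\delta=1/(4d^{2m})$, with $m$ as in Lemma 5.1. For every finite $L/K$, every $n$, and all sufficiently large $i$, some point of $f^{-n}(\alpha_i)$ has degree at least $\delta d^n$ over $L$.*

The essential point is that $\delta$ does not depend on $L$.

*Proof.* We may assume $n\ge m$. Suppose the assertion fails for an infinite set of $i$, and choose $\mathcal U$ containing that set. Write $f^n=P/Q$ in lowest terms. By Łoś's theorem, the irreducible factors of $P(Y)-t_0Q(Y)$ over $\mathbb K$ have degrees $a_\nu<\delta d^n$, where $\sum a_\nu=d^n$.

Let $F_0\subset\mathbb K$ be the finite extension of $\bar K(t_0)$ generated by the coefficients of the monic factors. For large $s$, put
$$F=F_0(t_s),\qquad q=[F:\bar K(t_s)],\qquad D=[F:\bar K(t_0)]=qd^s.$$
Here $q$ is bounded independently of $s$. If $f^n(y)=t_0$, then
$$F\otimes_{\bar K(t_0)}\bar K(y)=\prod_\nu W_\nu,$$
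where $W_\nu$ has degree $a_\nu$ over $F$ and degree $b_\nu=a_\nu D/d^n$ over $\bar K(y)$. Let $R_\nu$ be the degree of the ramification divisor of $W_\nu/F$. We bound $\sum R_\nu$ from both sides.

*Upper bound.* Castelnuovo's inequality [St, Theorem 3.11.3] gives
$$g(W_\nu)\le a_\nu g(F)+(a_\nu-1)(b_\nu-1).$$
By Riemann–Hurwitz, $R_\nu\le2(a_\nu-1)b_\nu$. Therefore
$$\sum R_\nu\le \frac{2D}{d^n}\sum a_\nu^2<2\delta Dd^n.$$

*Lower bound.* Take $a,b$ from Lemma 5.1. Let $z$ be their common image and $e<e'$ their local degrees.

The points of $f^{-(s-m)}(a)$ give $d^{s-m}$ places of $\bar K(t_s)$ with ramification index $e$ over $t_0=z$. For large $s$, at least half of them are unramified in $F$, by Lemma 5.2. So $F$ has at least $D/(2d^m)$ places of index $e$ over $z$. Similarly, $\bar K(y)$ has at least $d^{n-m}$ places of index $e'$ over $z$.

By Abhyankar's lemma, above each such pair of places the fields $W_\nu$ have $\gcd(e,e')$ places in total. Each has index $e'/\gcd(e,e')>1$ over $F$. Hence
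$$\sum R_\nu\ge \frac{D}{2d^m}\,d^{n-m}=2\delta Dd^n.$$
This contradicts the upper bound. ∎

*Proof of Theorem B(1).* By Theorem A, we may assume $\alpha$ is not preperiodic. Fix $r$ with $d^{-r}<\delta$, and a basis $N_1\supseteq N_2\supseteq\cdots$ of open normal subgroups of $\Gamma$.

Given $\nu$, let $w$ be $\nu$ times the number of subgroups of $\Gamma/N_\nu$, and put $n=w+2r$. Take $w$ consecutive sufficiently large integers $i$. For each, Proposition 5.3 gives $y_i\in f^{-n}(\alpha_i)$ whose $N_\nu$-orbit $O_i$ has at least $\delta d^n$ elements.

The stabilizer of $O_i$ in $\Gamma$ contains $N_\nu$. It has index at most $1/\delta$, because distinct translates of $O_i$ are disjoint. By the pigeonhole principle, one subgroup $U_\nu$ is this stabilizer for at least $\nu$ values of $i$.

Since $|O_i|>d^{n-r}$, we have $f^{n-r}(y_i)\ne\alpha_{i-r}$. So $y_i\in S(i-u_i,n-u_i)$ for some $0\le u_i<r$.

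Suppose a rigid coset $C=gN$ with $N\supseteq N_\nu$ meets $U_\nu$. For each of our $\nu$ values of $i$, an element of $C$ preserves $O_i$. After multiplication by a suitable element of $N_\nu$, it fixes $y_i$. Thus $i-u_i$ is $(n-r)$-good.

This gives at least $\nu/r$ distinct $(n-r)$-good integers among $w+r=n-r$ consecutive ones. Proposition 4.1 gives $\nu\le rB(C)$. We conclude that *each rigid coset meets only finitely many $U_\nu$.*

Pass to a subsequence along which $U_\nu N_j$ is eventually constant for every $j$. These eventual values decrease with $j$ and have index at most $1/\delta$. So their intersection $U$ is open, of index at most $1/\delta$.

If $g\in U$, every coset $gN$ meets infinitely many $U_\nu$, so none is rigid. By Theorem 2.3, almost no element of $U$ fixes an end. Take $K'=\bar K^U$. ∎

*Proof of Theorem B(2).* Over some finite extension $L/K'$ we have $f\circ\pi=\pi\circ\phi$ and $\alpha=\pi(P)$. Here $\phi$ is an affine endomorphism of degree $d$ of $\mathbb G_m$ or of an elliptic curve, and $\pi$ is nonconstant. Moving the origin to a fixed point of $\phi$, we may assume that $\phi$ is an isogeny. The point $P$ has infinite order because $\alpha$ is not preperiodic.

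By [Pe, Main Theorem], the order of $P$ modulo $\mathfrak p$ is prime to $d$ for a set of primes of $L$ of positive Dirichlet density. At such primes $P$ is periodic under $\phi$, so $\alpha$ is periodic under $f$. By (1), $\mathcal F_L>0$. Finally, $\mathcal F_{K'}\ge\mathcal F_L/[L:K']$. ∎

## 6. A criterion for polynomials

For $f\in K[x]$ put
$$\Phi_s(x,y)=\frac{f^s(x)-f^s(y)}{f^{s-1}(x)-f^{s-1}(y)}.$$
A *factor* of $\Phi_s$ will mean an irreducible factor over $\bar K$, monic in $y$. The group $\Gamma$ permutes these factors.

**Proposition 6.1.** *Let $f$ be a non-special polynomial. If $g\in\Gamma$ fixes a factor of $\Phi_s$ for every $s$, then $g$ lies in no rigid coset.*

*Proof.* Fix $C=gN$ and $n$. We show that all large $i$ are $n$-good. For rigid $C$ and $n>B(C)$, this contradicts Proposition 4.1.

Suppose infinitely many $i$ are not $n$-good, and choose $\mathcal U$ containing the set of them. Put $E=\bigcup_s\bar K(t_s)$. Let $\Omega\subset\bar K^*$ be the splitting field of $f^n(Y)-t_0$ over $\bar K(t_0)$.

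*Step 1: $\Omega\cap\mathbb K\subseteq E$.* Suppose $\theta\in\Omega\cap\mathbb K$ has degree $q>1$ over $E$. Choose $s\ge n$ such that its minimal polynomial is defined over $\bar K(t_s)$.

The ramification index of $\Omega$ over $t_0=\infty$ is $d^n$. By Abhyankar's lemma, $\bar K(t_s,\theta)/\bar K(t_s)$ is unramified at infinity. It therefore has two distinct finite branch points $a,b$.

Every point of $f^{-r}\{a,b\}$ at which $f^r$ is unramified is a branch point of $\bar K(t_{s+r},\theta)/\bar K(t_{s+r})$. By Lemma 5.2, there are at most $2q$ such points.

For $w\in\bar K$ set
$$c_r(w)=\begin{cases}e_{f^r}(w)/2-1&\text{if }f^r(w)\in\{a,b\},\\ e_{f^r}(w)-1&\text{otherwise.}\end{cases}$$
Since $\sum_w(e_{f^r}(w)-1)=d^r-1$, we have $\sum_wc_r(w)=-1$. At most $2q$ terms are negative, and each of those equals $-1/2$. So at most $4q$ terms are nonzero, for every $r$.

A free point $w$ with $c_r(w)\ne0$ would give $d^j$ points where $c_{r+j}\neq0$, which is impossible for large $j$. Hence, for free $w$, the local degree $e_{f^r}(w)$ depends only on $f^r(w)$. This contradicts Lemma 5.1.

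*Step 2.* By Step 1, for some $s\ge n$ all monic irreducible factors of $f^n(Y)-t_0$ over $\mathbb K$ are defined over $\bar K(t_s)$.

Take a $g$-stable component of the curve $\Phi_s=0$. Its image under $(x,y)\mapsto(x,f^{s-n}(y))$ is a $g$-stable irreducible curve $P(x,Y)=0$. We take $P$ monic in $Y$. It divides $\Phi_n(f^{s-n}(x),Y)$, so $P(t_s,Y)$ divides $f^n(Y)-t_0$. Thus $P(t_s,Y)$ is irreducible over $\mathbb K$.

Choose a finite Galois extension $L/K$ containing the coefficients of $P$, with $\mathrm{Gal}(\bar K/L)\subseteq N$. For $\mathcal U$-almost all $i$, the polynomial $P(\alpha_{i-s},Y)$ is irreducible over $L$. Its roots are permuted by $g$, and permuted transitively by $\mathrm{Gal}(\bar K/L)$. So some element of $C$ fixes a root $y$.

We have $\Phi_n(\alpha_{i-n},y)=0$. For large $i$ the polynomial $f^n(Y)-\alpha_i$ is separable, so $y\in S(i,n)$. Thus $i$ is $n$-good, contrary to the choice of $\mathcal U$. ∎

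## 7. Proof of Theorem C

### Groups containing a full cycle

Let $Z=\mathbb Z/D\mathbb Z$, and let $G\le\mathrm{Sym}(Z)$ contain $\tau:x\mapsto x+1$. The orbits of the stabilizer $G_0$ are called *suborbits*. Call a union of suborbits *invariant*. For invariant $X$,
$$\gamma(x+X)=\gamma(x)+X\qquad(\gamma\in G,\ x\in Z).\tag{5}$$
It follows that the subgroups $\langle X\rangle$ and $\operatorname{rad}X=\{a:a+X=X\}$ are invariant, and that the cosets of an invariant subgroup are blocks for $G$.

We use Schur's two multiplier theorems [W, Theorem 23.9]. Let $X$ be a suborbit.

- **(S1)** If $u\in Z^\times$, then $uX$ is a suborbit. Consequently, if $X\subseteq Z^\times$, the suborbits in $Z^\times$ are the cosets of a subgroup of $Z^\times$.
- **(S2)** Let $P\le Z$ have prime order $\ell$. Then $\{\ell x:x\in X,\ x+P\not\subseteq X\}$ is invariant.

The next lemma is closely related to the classification of arc-transitive circulants [Ko]. We give a direct proof.

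**Lemma 7.1.** *Let $e>1$ divide $D$, with $eZ$ invariant. Suppose the group $\bar G$ induced on $Z/eZ$ is doubly transitive, and is nonsolvable if $e$ is prime. Then $H\setminus eZ$ is a suborbit for some subgroup $H\le Z$.*

*Proof.* Each suborbit outside $eZ$ maps onto $(Z/eZ)\setminus\{0\}$. Choose such a suborbit $X$ with $H=\langle X\rangle$ minimal. Replace $G$ by the group that the stabilizer of $H$ induces on $H$. This changes neither $\bar G$ nor the suborbits inside $H$.

We may thus assume that *every suborbit outside $eZ$ generates $Z$*. It suffices to prove that $\operatorname{rad}X=eZ$. Reducing modulo $e$ shows that $\operatorname{rad}X\subseteq eZ$. Passing to $Z/\operatorname{rad}X$ preserves our assumptions. So we may assume $\operatorname{rad}X=0$, and must prove that $D=e$.

For nonzero $i\in Z/eZ$, let $X_i$ be the part of $X$ over $i$. By (5),
$$\gamma(a+X_i)=\gamma(a)+X_{\gamma(i)}\qquad(\gamma\in G_0,\ a\in eZ).$$
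So the groups $\operatorname{rad}X_i$ all have the same order. Being subgroups of a cyclic group, they are equal. They are therefore contained in $\operatorname{rad}X=0$.

Suppose a prime $\ell$ divides $D/e$, and let $P\subseteq eZ$ have order $\ell$. Some $x\in X_1$ satisfies $x+P\not\subseteq X$. The invariant set in (S2) lies in the proper subgroup $\ell Z$, so it contains no suborbit outside $eZ$. Thus $\ell x\in eZ$, which forces $e=\ell$.

It remains to exclude the case where $e=p$ is prime and $D=p^k$ with $k\geq2$. Here $p\ge5$, since $\bar G$ is nonsolvable. By (S1), $X$ is a coset of a subgroup $U$ of the cyclic group $Z^\times$. As $\operatorname{rad}X=0$, we have $1+p^{k-1}\notin U$. So $p\nmid|U|$, and $X$ injects into $(Z/pZ)^\times$.

Suppose $\gamma\in G$ fixes a point $x$, and either has $p$-power order or acts trivially on $Z/pZ$. Then $\gamma$ fixes $x+X$ pointwise. Since $X$ generates $Z$, it follows that $\gamma=1$. Therefore $\langle\tau\rangle$ is a Sylow $p$-subgroup of $G$, and $\langle\tau^p\rangle=\ker(G\to\bar G)$.

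Let $G_1$ be the centralizer of $\tau^p$, a normal subgroup of $G$. No nontrivial automorphism of $\langle\tau\rangle$ of order prime to $p$ fixes $\tau^p$. By Burnside's transfer theorem, $G_1$ has a normal $p$-complement $Q$.

The image of $Q$ in $\bar G$ is normal and has order prime to $p$. Since $\bar G$ is transitive of degree $p$, this image is trivial. So $Q=1$, and $G_1=\langle\tau\rangle$ is normal in $G$. Then $\bar G\le\mathrm{AGL}_1(\mathbb F_p)$ is solvable, a contradiction. ∎

### Factors and suborbits

Let $F\in\bar K[x]$ have degree $D$, and let $\zeta$ be a primitive $D$-th root of unity. The roots of $F(y)=F(x)$ have expansions $y_j=\zeta^jx+O(1)$ at infinity, for $j\in Z$. With this labelling, the monodromy group of $F$ contains $\tau$ as an inertia generator at infinity.

The irreducible factors of $F(x)-F(y)$ correspond to the suborbits $X$, and the factor attached to $X$ has leading form $\prod_{j\in X}(y-\zeta^jx)$. In particular, a factor of $\Phi_s$ is determined by its leading form. So *it is fixed by $g\in\Gamma$ exactly when its leading form is.*

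*Proof of Theorem C(1).* By Theorem A we may assume $\alpha$ is not preperiodic. Write $f=h_1\circ h\circ h_2$ over $\bar K$, where $h$ is indecomposable of degree $e$ and not of Schur type.

The monodromy group of $h$ is primitive and contains an $e$-cycle. By theorems of Burnside and Schur [W], it is doubly transitive or solvable of prime degree. If it were solvable of prime degree, it would be cyclic or dihedral, and $h$ would be a power or Chebyshev polynomial up to linear changes of variable [Fr].

So Lemma 7.1 applies to $F=h\circ h_2\circ f^{s-1}$. It gives an irreducible factor of $F(x)-F(y)$ whose leading form has rational coefficients. This factor divides $f^s(x)-f^s(y)$. It does not divide $f^{s-1}(x)-f^{s-1}(y)$, because its suborbit lies outside $eZ$.

Thus every $\Phi_s$ has a factor fixed by all of $\Gamma$. By Proposition 6.1 there are no rigid cosets, and Theorem 2.3 gives $\mathcal F_K(f,\alpha)=0$. ∎

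*Proof of Theorem C(2).* Let $\Sigma\subseteq\Gamma$ be the open and closed set of elements that fix no factor of $\Phi_1$. We claim that
$$\text{each }g\notin\Sigma\text{ fixes a factor of every }\Phi_s.\tag{6}$$
Granting this, Proposition 6.1 and Theorem 2.3 give $\mathcal F_K(f,\alpha)\le\mu(\Sigma)$. For preperiodic $\alpha$, the same inequality follows from Theorem A.

If $(f(x)-f(y))/(x-y)$ has no absolutely irreducible factor over a finite field, then $f$ permutes that field [Co]. So $f$ permutes $\mathbb F_{\mathfrak p}$ for all but finitely many $\mathfrak p$ with Frobenius in $\Sigma$. At a prime where $f$ is a permutation, every point is periodic. Comparing densities by (1) proves the first assertion. If $\Phi_1$ is absolutely irreducible, then $\Sigma$ is empty, which proves the second.

It remains to prove (6).

*The case $f=x^d+c$.* Here
$$\Phi_s=\prod_{\omega^d=1,\ \omega\ne1}\big(f^{s-1}(x)-\omega f^{s-1}(y)\big).$$
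Each term defines a plane curve that is smooth at infinity. An affine singular point would give $f^i(0)=\omega f^j(0)$ for some $i,j\ge1$. Then $f^{i+1}(0)=f^{j+1}(0)$, so $i=j$ and $f^i(0)=0$, which is impossible. The curves are therefore smooth, hence irreducible, and (6) follows.

*The case $d=p$ prime.* The factors of $\Phi_s$ correspond to the suborbits in $(\mathbb Z/p^s)^\times$. By (S1), these are the cosets of a subgroup $U_s$. An element of $\Gamma$ fixes one of them exactly when its cyclotomic character modulo $p^s$ lies in $U_s$. Applying $f\times f$ shows that $U_{s+1}$ maps onto $U_s$.

It suffices to show that $U_s$ is the full preimage of $U_1$. For odd $p$, this follows if $p$ divides $|U_2|$. For $p=2$, it follows if $U_3=(\mathbb Z/8)^\times$.

Let $p=2$. Conjugate $f$ to $x^2+c$, where $c\ne0,-2$. Then
$$\Phi_3=(x^2+c)^2+(y^2+c)^2+2c.$$
This projective quartic is smooth, except for one ordinary node when $c=-1$. By Bézout's theorem it is irreducible, as required.

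Let $p$ be odd. If $f$ is not of Schur type, (6) was proved in part (1). Otherwise its monodromy group is cyclic or dihedral, so $U_1\subseteq\{\pm1\}$.

Suppose $p\nmid|U_2|$. Then $U_2\subseteq\{\pm1\}$. By (5), the monodromy group of $f^2$ preserves a $p^2$-gon. The total ramification over finite points is $p^2-1$. A reflection contributes $(p^2-1)/2$, and a nontrivial rotation contributes $p^2-p$ or $p^2-1$. This leaves two possibilities.

- The map $f^2$ has a single finite critical point $z$. Then $z$ is the only finite critical point of $f$, and $f^{-1}(z)=\{z\}$. So $f$ is conjugate to $x^p$.
- The map $f^2$ has two finite critical values $a,b$, with reflections as inertia generators. These induce reflections modulo $p$. So $f$ has one simple point over each of $a,b$, and all its other points over them are double. The values $f(a),f(b)$ are critical values of $f^2$, so they lie in $\{a,b\}$. Also $a,b$ are not critical for $f$, since $f^2$ has no finite point of local degree $4$. Thus $a,b$ are the two simple points. The function equal to $2$ on $\{a,b\}$ and to $1$ elsewhere satisfies (4).

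In both cases $f$ is special, a contradiction. ∎

## 8. Stability, and proof of Corollary D

Periodicity modulo one prime also gives a test for the irreducibility of all iterates.

**Lemma 8.1.** *Let $f\in K(x)$ have good reduction $\bar f$ at $\mathfrak p$. Suppose that:*

- *$\bar\alpha$ is a noncritical fixed point of $\bar f$;*
- *some noncritical $w\in\mathbb P^1(\mathbb F_{\mathfrak p})$ has $\bar f(w)=\bar\alpha$, and $\bar f^{-1}(w)$ consists of $d$ points conjugate over $\mathbb F_{\mathfrak p}$;*
- *$f^{-1}(\alpha)$ consists of $d$ points conjugate over $K$.*

*Then $f^{-n}(\alpha)$ consists of $d^n$ points conjugate over $K$, for every $n$.*

*Proof.* Assume this for some $n\geq1$. The point $w$ is a simple point of $\bar f^{-n}(\bar\alpha)$. By Hensel's lemma it lifts to some $\beta\in f^{-n}(\alpha)$ defined over $K_{\mathfrak p}$. A preimage of $\beta$ has degree $d$ over $K_{\mathfrak p}$, hence over $K(\beta)$. So it has degree $d^{n+1}$ over $K$. ∎

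*Proof of Corollary D.* We use two results of Jones and Levy [JL, Theorems 1.3 and 1.7]. Let $f$ have good reduction at a prime of residue characteristic $p$. Then $(f,\alpha)$ is eventually stable in each of these cases:

- **(i)** $\bar f$ is a Möbius transformation of $x^{p^j}$, and $\alpha$ is not periodic;
- **(ii)** $\bar f^{-1}(\bar\alpha)=\{\bar\alpha\}$ and $f(\alpha)\ne\alpha$.

Parts (1) and (2) follow from (ii), Theorem C(1) and the bound (1).

For part (3), consider the family $f=x(x-w)q(x)$ with $q$ monic of degree $d-2$. We claim that the generic geometric Galois group of $f(x)-w$ is $S_d$.

Specialize to $f=x^d-w^{d-1}x$ and put $x=wy$. The equation becomes $y^d-y=w^{1-d}$. The polynomial $y^d-y$ has $d-1$ distinct nonzero critical values, so its monodromy group is $S_d$. The cyclic cover $w\mapsto w^{1-d}$ is unramified over those values. Hence the group over $\mathbb C(w)$ is a normal subgroup of $S_d$ containing a transposition. This proves the claim.

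By Chebotarev's theorem over finite fields, $f(x)-w$ is irreducible for $(1/d+o(1))p^{d-1}$ pairs $(w,q)$ over $\mathbb F_p$. Only $O(p^{d-2})$ pairs have $f'(0)f'(w)=0$, and each $f$ arises from at most $d$ pairs. So for large $p$, a proportion at least $1/(2d^2p)$ of the monic polynomials of degree $d$ over $\mathbb F_p$ satisfy the first two conditions of Lemma 8.1 with $\alpha=0$.

Since $\sum1/p$ diverges, the Chinese remainder theorem shows that 100% of monic integer polynomials satisfy these conditions at some prime. Also, 100% are irreducible, are non-special and have monodromy group $S_d$. For all such $f$, Lemma 8.1 shows that every iterate is irreducible. Now apply Theorem C(1) if $d\ge4$, and Theorem C(2) if $d\le3$.

For part (4) with $\alpha$ not periodic, use (i) and Theorem C(2). Suppose instead that $\alpha$ lies on a cycle $\mathcal C$. Discard the finitely many primes at which $a$ is congruent to a point of $\mathcal C$.

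At any remaining prime of good reduction in $\mathrm{Div}(f,a,\alpha)$, the reduced orbit of $a$ enters the reduced cycle through a point $-\gamma$, where $\gamma\in\mathcal C$ and $-\gamma\notin\mathcal C$. These finitely many points $-\gamma$ are not periodic. So each $\mathrm{Div}(f,a,-\gamma)$ has density zero, and the result follows. ∎

**Example 8.2.** The extension in Theorem B can be necessary even in degree two. Let
$$f(x)=\frac{x^2+4x+2}{2x},\qquad\alpha=1.$$
Lemma 8.1 applies with $p=5$ and $w=2$. The map has a fixed point with multiplier $\sqrt6-2\in(0,1)$, so it is not postcritically finite and hence not special.

The fibres of $f$ are the pairs $\{y,2/y\}$. A point $y\in\mathbb F_p$ lies in the image of $f$ exactly when $\Delta(y)=y^2-4y+2$ is a square, and $\Delta(2/y)=2\Delta(y)/y^2$. If $2$ is a nonsquare modulo $p$, each fibre therefore contains exactly one point of the image, so $f$ permutes its image. Since $\Delta(1)=-1$, the point $1$ is periodic modulo every prime $p\equiv5\pmod 8$. Thus $\mathcal F_{\mathbb Q}(f,1)\ge1/4$.
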